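# Fourier's law for weakly coupled geodesic flows via the energy-dissipation principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider lattice diffusions in which neighbouring sites exchange energy with a degenerate, homogeneous mobility. Dolgopyat and Liverani obtained such a diffusion as the weak-coupling limit of a Hamiltonian lattice of geodesic flows in negative curvature. Its hydrodynamic limit is the missing step between this mechanical system and the heat equation.

We prove that limit in every lattice dimension and for all times, for local-equilibrium data with any positive Hölder temperature profile. For the geodesic flows the heat conductivity is $\kappa T^{-3/2}$, where $\kappa\in(0,\infty)$ is given by a variational formula. The proof passes to the limit in the energy-dissipation inequality and then tilts the entropy. It needs no spectral gap for the dynamics.

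## 1 Introduction

Deriving the heat equation from the Hamiltonian dynamics of a solid is an old problem, see [BLR00]. For weakly coupled chaotic systems there is a programme in two steps [GG08, DL11, LO12]. First the coupling tends to zero, and the energies $\eta_x$ of the individual systems become a Markov process. Then one takes the diffusive limit of this process.

Dolgopyat and Liverani [DL11] carried out the first step for a purely Hamiltonian model, a lattice of geodesic flows on a negatively curved manifold of dimension $2\gamma\ge3$. The resulting generator is

$$
L=\sum_{\{x,y\}\text{ neighbours}}\frac1h(\partial_y-\partial_x)\,h\,a(\eta_x,\eta_y)\,(\partial_y-\partial_x),\qquad h=\prod_x\eta_x^{\gamma-1},\qquad a(r,s)\asymp\frac{rs}{(r+s)^{3/2}}. \tag{1.1}
$$

To our knowledge the second step has remained open. The closest result is due to Liverani, Olla and Sasada [LOS15]. Under additional conditions on the coefficients, they show that the *equilibrium fluctuations* of diffusions of this type follow the linearized heat equation. Related derivations concern other settings: a harmonic chain under an external chaotic force [CLO23], and dilute gases near a constant state [DHM25].

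The model (1.1) is non-gradient, and $a$ degenerates at both cold and hot sites. Varadhan's non-gradient method [Var93] rests on a description of closed forms whose usual proof needs a sharp spectral gap, see [BS21]. The alternative in [FGW24] treats exclusion processes with uniformly positive rates.

The goal of this paper is to carry out the second step. Theorem 3.3 gives the hydrodynamic limit for a class of mobilities containing (1.1). Corollary 3.4 deduces that the temperature of the Hamiltonian system obeys

$$
\gamma\,\partial_tT=\operatorname{div}\big(\kappa\,T^{-3/2}\nabla T\big).
$$

We use the approach of Mielke, Peletier and Stephan [MPS21] to fast-slow reaction systems, in which the limit is taken in the energy-dissipation principle. Here the slow variable is the energy profile, and all other local statistics are fast. Three observations from that work carry over.

1. Tilting the entropy by a linear function of the slow variable changes the reference measure but not the dissipation potential. Our tilted reference measures are the local Gibbs measures.
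2. A dissipation bound gives time regularity of the slow variable. The effective dissipation is found by minimizing over the fast directions.
3. The same bound forces the fast variables into equilibrium, here into mixtures of product Gamma measures.

The main difficulty is that the fast directions form an infinite-dimensional space. Theorem 3.1 shows that the limiting microscopic force nevertheless has only $d$ free parameters. Its proof controls the potential of a closed form only *in probability* and then truncates it. This replaces the spectral gap.

A second difficulty is that the local temperature might oscillate, and energy might escape to a few very hot sites. We allow both defects in the limit and remove them afterwards by a time-dependent tilt.

Several other ideas are borrowed. The last step is a version of Yau's relative entropy method [Yau91, FUY96], in the form of weak-strong uniqueness for measure-valued solutions [BDS11]. Gradient structures were used for hydrodynamic limits in [FS16]. Localization by conditional expectations comes from [Var93], see also [GGM22]. Sublinearity under moment conditions and detours around weak bonds are familiar from random conductance models [ADS15, FHS19].

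The result has limitations. The initial data are well prepared, and the coupling tends to zero before the lattice grows. We prove the liminf half of EDP-convergence along solutions, not full $\Gamma$-convergence. Heat baths and the jump process of [GG08] are not treated.

## 2 Modeling of energy exchange

We introduce the diffusions, then their gradient structure, and finally the mechanical model.

### 2.1 Energy-exchange diffusions

Fix $d\ge1$ and put $Q=[0,1]^d$, $\Lambda_N=\{1,\dots,N\}^d$ and $B_n=\{-n,\dots,n\}^d$. A *bond* is a pair $b=(x,y)$ with $y=x+e_i$. For energies $\eta_x>0$ we write $a_b=a(\eta_x,\eta_y)$ and

$$
\partial_b=\partial_{\eta_y}-\partial_{\eta_x},\qquad \partial_b^*F=-h^{-1}\partial_b(hF)=-\partial_bF-(\gamma-1)\big(\eta_y^{-1}-\eta_x^{-1}\big)F .
$$

**Assumption 2.1.** We have $\gamma>1$, $0<\alpha<1$ and $a(r,s)=rs\,G(r,s)$. The function $G$ is symmetric, smooth on $(0,\infty)^2$ and homogeneous of degree $\alpha-2$. Both $G$ and $r\partial_rG$ extend continuously to $[0,\infty)^2\setminus\{0\}$, and $G>0$ there.

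This assumption is in force throughout. Let

$$m_\theta(dr)=\Gamma(\gamma)^{-1}\theta^{-\gamma}r^{\gamma-1}e^{-r/\theta}dr,$$

which has mean $\gamma\theta$, and let $\mu_\theta$ be the corresponding product measure. Expectations are written $\mu_\theta[F]$. The operator $\partial_b^*$ is the formal adjoint of $\partial_b$ for every $\mu_\theta$. With $W(r)=r(1+r)^{\alpha-2}$ we have

$$
a\le C(r+s)^\alpha,\qquad \frac1a\le C(r+s)^{1-\alpha}\Big(\frac1r+\frac1s\Big), \tag{2.1}
$$

$$
\int a(r,s)\,m_\theta(ds)\le C_\theta W(r),\qquad a(r,s)\ge c\,W(r)\frac{s}{(1+s)^2}. \tag{2.2}
$$

In particular $a$ and $1/a$ are $\mu_\theta$-integrable.

Set $L_N=-\sum_{b\subset\Lambda_N}\partial_b^*a_b\partial_b$. This operator conserves the total energy and is elliptic on each energy simplex. The instantaneous energy current through $b$ is $j_b=-\partial_b^*a_b$. It is bounded by $C(\eta_x+\eta_y)^{\alpha-1}$ and so lies in $L^2(\mu_\theta)$.

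Let $P_t^N$ be the law at time $t$ of the minimal diffusion generated by $N^2L_N$. Its Dirichlet form is the closure of $N^2\sum_b\mu_\theta[a_b(\partial_bF)^2]$ on $C_c^\infty$.

**Lemma 2.2 (Approximation).** *Let $\Lambda$ be a box. Suppose $F\in L^2(\mu_\theta)$ on $(0,\infty)^\Lambda$ has weak derivatives $\partial_bF\in L^2(a_b\mu_\theta)$ for $b\subset\Lambda$. Then $F$ can be approximated in these norms by functions in $C_c^\infty((0,\infty)^\Lambda)$.*

*Proof.* By truncation we may assume that $F$ is bounded. Take a smooth $c$ with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $S=\sum_x\eta_x$ and $c_k=(1-c(S/k))\prod_xc(k\eta_x)$. Since $\partial_bS=0$, (2.2) gives $\mu_\theta[a_b(\partial_bc_k)^2]\le Ck^{1-\gamma}\to0$. Hence $c_kF\to F$, and it remains to mollify $c_kF$. ∎

In particular constants belong to the form domain. The process therefore does not reach the boundary if its initial law is absolutely continuous.

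### 2.2 Gradient structure and tilting

Let $\mathfrak h=\prod_x\eta_x^{\gamma-1}d\eta_x/\Gamma(\gamma)$. For a law $P$ on $(0,\infty)^{\Lambda_N}$ define

$$
\mathcal E_N(P)=N^{-d}\int\log\frac{dP}{d\mathfrak h}\,dP,\qquad \rho^N=N^{-d}\sum_xP[\eta_x]\,\delta_{x/N}.
$$

The forward equation is formally the gradient flow of $\mathcal E_N$ for the dual dissipation potential $\frac12N^{2-d}\sum_bP[a_b(\partial_b\Xi)^2]$.

For a positive $T\in C(Q)$ let $\mu_T^N=\bigotimes_xm_{T(x/N)}$ be the local Gibbs measure. Relative entropy with respect to it is a tilt of $\mathcal E_N$:

$$
N^{-d}H(P\,|\,\mu^N_T)=\mathcal E_N(P)+\int_Q\frac{d\rho^N}{T}+\gamma N^{-d}\sum_x\log T(x/N). \tag{2.3}
$$

At mean energy $\gamma\theta$ per site, $\mathcal E_N$ is thus minimized by $\mu_\theta$, with value

$$\mathsf E(\theta)=-\gamma(1+\log\theta).$$

Fix a reference measure $\mu=\mu_{\theta_0}$ and write $P_t^N=f_t\mu$. If $f_0$ is bounded, the standard calculus of symmetric diffusion semigroups gives the energy-dissipation inequality

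$$
\mathcal E_N(P_t^N)+\int_s^t\mathcal I_N\le\mathcal E_N(P_s^N),\qquad \mathcal I_N(t)=N^{2-d}\sum_b\mu\Big[a_b\frac{(\partial_bf_t)^2}{f_t}\Big]. \tag{2.4}
$$

For $F$ in the form domain and $t>0$ it also gives

$$
\frac d{dt}P_t^N[F]=-N^2\sum_b\mu[a_b\,\partial_bF\,\partial_bf_t]. \tag{2.5}
$$

Finally, if $\psi$ is smooth with $\psi^2/a_b\in L^1(\mu)$ and $\partial_b^*\psi\in L^2(\mu)$, approximating $f_t$ by $C_c^\infty$ functions yields

$$
P_t^N[\partial_b^*\psi]=\mu[\psi\,\partial_bf_t]. \tag{2.6}
$$

### 2.3 Weakly coupled geodesic flows

Let $M$ be a smooth closed connected Riemannian manifold of negative sectional curvature and dimension $2\gamma\ge3$. Let $V\in C^\infty(M\times M)$ be symmetric and not identically zero, with $\int_MV(q,q')\,dq'=0$ for all $q$. On $(T^*M)^{\Lambda_N}$ consider the Hamiltonian

$$
\mathsf H_\varepsilon=\sum_x\tfrac12|p_x|^2+\varepsilon\sum_{(x,y)\subset\Lambda_N}V(q_x,q_y). \tag{2.7}
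$$

Let $g^t$ be the geodesic flow on the unit tangent bundle, with normalized Liouville measure $dz$. We lift functions on $M$ to this bundle and set

$$K(t_1,t_2)=\iint V(z_1,z_2)\,V(g^{t_1}z_1,g^{t_2}z_2)\,dz_1dz_2 .$$

**Theorem 2.3 (Weak-coupling limit, [DL11]).** *Fix $N$ and positive initial kinetic energies. Let the initial positions and directions be Liouville distributed, independently at different sites. As $\varepsilon\to0$, the process $\big(\frac12|p_x(\varepsilon^{-2}t)|^2\big)_{x\in\Lambda_N}$ converges in law to the diffusion with generator $L_N$, where, with a normalizing constant $c_0>0$,*

$$
a(r,s)=-c_0\,r\int_{\mathbb R}(\partial_1^2K)\big(\sqrt{2r}\,t,\sqrt{2s}\,t\big)\,dt. \tag{2.8}
$$

The behaviour of $a$ near the axes is also described in [DL11]. We need positivity for every ratio $r/s$, so we verify our assumption directly.

**Lemma 2.4.** *The mobility (2.8) satisfies Assumption 2.1 with $\alpha=1/2$.*

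*Proof. Step 1. A formula for $G$.* The geodesic flow mixes smooth functions exponentially fast [Liv04]. Apply this in the factor with the larger $|t_i|$. Since $V$ has mean zero in each variable, $K$ and all its derivatives decay exponentially. As $K$ is positive definite, $\widehat K$ is a nonnegative Schwartz function. Fourier inversion in (2.8) gives $a=rsG$ with

$$G(r,s)=c_1\int_{\mathbb R}z^2\,\widehat K\big(\sqrt s\,z,-\sqrt r\,z\big)\,dz,\qquad c_1>0 .$$

Regularity and homogeneity of degree $-3/2$ follow. Symmetry follows from $K(t_1,t_2)=K(t_2,t_1)=K(-t_1,-t_2)$. For positivity it suffices to show $\widehat K(0)>0$.

*Step 2. Positivity.* For smooth mean-zero functions on $M$ let $\Pi(F,F')=\int_{\mathbb R}\int F\cdot F'\circ g^t\,dz\,dt$. If $\Pi(F,F)=0$, then $F$ is an $L^2$ coboundary. By Livšic's theorem [Lvs72] it integrates to zero over every closed geodesic. In negative curvature this forces $F=0$ [CS98].

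Suppose that $(\Pi\otimes\Pi)(V,V)=\iint K$ vanishes. By Cauchy–Schwarz, $(\Pi\otimes\Pi)(V,F\otimes F')=0$ for all $F,F'$. The choice $F(q)=\Pi(V(q,\cdot),F')$ gives $\Pi(F,F)=0$. Thus $\Pi(V(q,\cdot),F')=0$ for all $q$ and $F'$. Taking $F'=V(q,\cdot)$ gives $V=0$, a contradiction. ∎

## 3 Effective gradient structure and main results

We first define the effective conductivity and then state the results. The proofs follow in Sections 4–6.

### 3.1 Harmonic forms and the conductivity

Let $\Omega=(0,\infty)^{\mathbb Z^d}$, with shifts $\tau_x$. Let $\mathcal C$ be the space of smooth local functions that are bounded together with their first derivatives.

A *form* at temperature $\theta$ is a function $\omega:\Omega\to\mathbb R^d$ with

$$\|\omega\|_\theta^2=\sum_i\mu_\theta[a_{(0,e_i)}\omega_i^2]<\infty .$$

We put $\omega_{(x,x+e_i)}=\tau_x\omega_i$. Since $1/a$ is integrable, this norm controls the $L^1(\mu_\theta)$ norm.

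A form is *closed* if its oriented sum around every lattice square vanishes and

$$
\mu_\theta[\omega_b\,\partial_{b'}^*g]=\mu_\theta[\omega_{b'}\,\partial_b^*g]\qquad\text{for all boxes }\Lambda,\ \ b,b'\subset\Lambda,\ \ g\in C_c^\infty((0,\infty)^\Lambda). \tag{3.1}
$$

Constant vectors are closed forms. So are the *exact* forms

$$(\mathrm Dg)_i=\sum_x\partial_{(0,e_i)}\tau_xg,\qquad g\in\mathcal C,$$

which have mean zero by shift invariance. A closed form is *harmonic* if it is orthogonal to all exact forms, that is,

$$
\sum_b\mu_\theta[a_b\,\omega_b\,\partial_bg]=0\qquad\text{for all }g\in\mathcal C. \tag{3.2}
$$

For $\zeta\in\mathbb R^d$, let $\omega^\zeta$ be $\zeta$ minus its orthogonal projection onto the closure of the exact forms. Then $\omega^\zeta$ is harmonic and has mean $\zeta$. Lattice symmetry and scaling give

$$
\|\omega^\zeta\|_\theta^2=\sigma(\theta)|\zeta|^2,\qquad \mu_\theta[a_{(0,e_i)}\omega_i^\zeta]=\sigma(\theta)\zeta_i,\qquad\sigma(\theta)=\kappa\theta^\alpha, \tag{3.3}
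$$

where

$$
\kappa=\inf_{g\in\mathcal C}\|e_1+\mathrm Dg\|_1^2,\qquad 0<\mu_1[1/a]^{-1}\le\kappa\le\mu_1[a]<\infty. \tag{3.4}
$$

The lower bound is Cauchy–Schwarz applied to $\mu_1[\omega_1^{e_1}]=1$.

**Theorem 3.1 (Harmonic forms).** *Every harmonic form $\omega$ at temperature $\theta$ equals $\omega^\zeta$ with $\zeta=\mu_\theta[\omega]$.*

The effective gradient system has state $\gamma T$, driving functional $\int\mathsf E(T)\,du$ and dual dissipation potential $\frac12\int\sigma(T)|\nabla\Xi|^2du$. Its gradient-flow equation is

$$
\gamma\,\partial_tT=\operatorname{div}\big(\kappa T^{\alpha-2}\nabla T\big)\ \text{ in }Q,\qquad\partial_nT=0\ \text{ on }\partial Q,\qquad T(0)=T_0. \tag{3.5}
$$

Let $T_0$ be positive and Hölder continuous. Even reflection makes (3.5) a periodic problem. By the maximum principle and classical theory [LSU68], it has a global solution with values in $[\min T_0,\max T_0]$. This solution is Hölder continuous up to $t=0$ and smooth for $t>0$. Interior estimates on cylinders of radius $\sqrt t/2$ give, on bounded time intervals,

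$$
\mathsf m(t):=\|\partial_tT\|_\infty+\|\nabla^2T\|_\infty+\|\nabla T\|_\infty^2\le Ct^{\delta-1}\qquad\text{for some }\delta>0. \tag{3.6}
$$

### 3.2 The limit of the energy-dissipation inequality

We use the bounded observable $\chi(r)=1-e^{-r}$ to measure the local temperature. Put

$$\varphi(\theta)=m_\theta[\chi]=1-(1+\theta)^{-\gamma},\qquad w(\theta)=\theta^2\varphi'(\theta)>0 .$$

Since $\gamma>1$, the function $w^2/\sigma$ is bounded.

**Theorem 3.2 (Compactness and liminf estimate).** *Fix $t_*>0$. Suppose each $P_0^N$ has a bounded density with respect to $\mu$, and $H(P_0^N|\mu)\le CN^d$. Then every subsequence has a further subsequence along which*

$$\mathcal E_N(P_t^N)\to E(t),\qquad\rho_t^N\rightharpoonup\rho_t\qquad\text{for all }t\in[0,t_*],$$

*with $\rho_t$ weakly continuous in $t$. Moreover, there are probability measures $\pi_{t,u}(d\theta)$ on $(0,\infty)$ and a measurable field $\zeta(t,u,\theta)\in\mathbb R^d$ with the following properties, where $\langle\cdot\rangle$ denotes integration against $\pi_{t,u}$.*

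*(i) For almost every $t$, we have $\rho_t\ge\gamma\langle\theta\rangle\,du$ and $E(t)\ge\int_Q\langle\mathsf E\rangle\,du$.*

*(ii) For every $t$, we have $E(t)+\int_0^t\int_Q\langle\sigma|\zeta|^2\rangle\le E(0)$.*

*(iii) The mean currents $N^{1-d}\sum_xP_t^N[j_{(x,x+e_i)}]\,\delta_{x/N}\,dt$ converge weakly to $-\langle\sigma\zeta_i\rangle\,du\,dt$. For smooth $J$ on $[s,t]\times Q$,*

$$\int J(t)\,d\rho_t-\int J(s)\,d\rho_s=\int_s^t\!\!\int\partial_tJ\,d\rho-\int_s^t\!\!\int_Q\langle\sigma\zeta\rangle\cdot\nabla J .$$

*(iv) For smooth vector fields $A$ on $[s,t]\times Q$ with $A\cdot n=0$ on $\partial Q$,*

$$\int_s^t\!\!\int_Q\big(\langle w\zeta\rangle\cdot A+\langle\varphi\rangle\operatorname{div}A\big)=0 .$$

Property (iv) is a weak form of $\zeta=\nabla(-1/\theta)$.

### 3.3 The heat equation and Fourier's law

**Theorem 3.3 (Hydrodynamic limit).** *Let $d\ge1$ and let Assumption 2.1 hold. Let $T_0$ be positive and Hölder continuous on $Q$, and let $T$ solve (3.5). If $H(P_0^N|\mu_{T_0}^N)=o(N^d)$, then for every $t\ge0$:*

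*(a) $H(P_t^N\,|\,\mu_{T(t)}^N)=o(N^d)$.*

*(b) For every $J\in C(Q)$, $N^{-d}\sum_xJ(x/N)\eta_x\to\gamma\int_QJ\,T(t)\,du$ in $P_t^N$-probability.*

*(c) If $P_0^N=\mu_{T_0}^N$, the mean currents in Theorem 3.2(iii) converge weakly on $[0,t]\times Q$ to $-\kappa T^{\alpha-2}\nabla T$.*

**Corollary 3.4 (Heat equation from Hamiltonian dynamics).** *Let $M$ and $V$ be as in Section 2.3, and let $T_0$ be as above. Start the flow of (2.7) from the probability measure proportional to*

$$\exp\Big(-\sum_x\frac{|p_x|^2}{2T_0(x/N)}\Big)\,dq\,dp .$$

*Let $T$ solve (3.5) with $\alpha=1/2$ and with $\kappa$ given by (2.8) and (3.4). Then for all $t\ge0$, $J\in C(Q)$ and $\delta>0$,*

$$
\lim_{N\to\infty}\limsup_{\varepsilon\to0}\ \mathbb P\Big(\Big|N^{-d}\sum_xJ(x/N)\,\tfrac12\big|p_x(\varepsilon^{-2}N^2t)\big|^2-\gamma\int_QJ\,T(t)\,du\Big|\ge\delta\Big)=0 .
$$

*Proof.* The initial kinetic energies have law $\mu_{T_0}^N$. Given these energies, the positions and directions are Liouville distributed. By Theorem 2.3 and dominated convergence, the law of the energies at time $\varepsilon^{-2}N^2t$ tends to $P_t^N$. Now apply Lemma 2.4 and Theorem 3.3(b). ∎

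## 4 The limiting equation

We deduce Theorem 3.3 from Theorem 3.2 by tilting with $1/T$.

*Proof of Theorem 3.3. Step 1. Reduction.* Choose $\theta_0\ge\max T_0$, so that $\mu_{T_0}^N$ has a bounded density with respect to $\mu$. For general data, condition $P_0^N$ on $\{f_0\le k\}$. As $k\to\infty$ with $N$ fixed, the initial relative entropies converge, and the laws at time $t$ converge in total variation. By lower semicontinuity and a diagonal choice of $k$, it suffices to prove (a) for bounded densities.

The entropy inequality bounds the initial mean energy per site. Hence (2.3) gives $H(P_0^N|\mu)\le CN^d$. Take a subsequence as in Theorem 3.2. By (2.3), the normalized relative entropies converge for every $t$ to

$$\mathcal H(t)=E(t)+\int\frac{d\rho_t}{T}+\gamma\int_Q\log T\,du .$$

This function is bounded and nonnegative, and $\mathcal H(0)=0$. Put $\ell(z)=z-1-\log z$ and $\rho_t^\infty=\rho_t-\gamma\langle\theta\rangle du\ge0$. Property (i) gives

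$$
\mathcal H(t)\ge\gamma\int_Q\langle\ell(\theta/T)\rangle\,du+\int\frac{d\rho_t^\infty}{T}\qquad\text{for almost every }t. \tag{4.1}
$$

*Step 2. The tilted inequality.* Let

$$\xi=\frac{\nabla T}{T^2},\qquad A=\frac{\sigma(T)}{w(T)}\,\xi .$$

Then $A\cdot n=0$ on $\partial Q$. Use (iii) with $J=1/T$, and (iv) with this $A$. We may let $s\downarrow0$ in both identities, by (3.6), (ii) and the weak continuity of $\rho$. Adding (ii) gives

$$
\mathcal H(t)\le\int_0^t\!\!\int_Q\Big\langle-\sigma|\zeta|^2+\zeta\cdot(\sigma\xi+wA)+\varphi\operatorname{div}A+\gamma(\theta-T)\,\partial_t\tfrac1T\Big\rangle+\int_0^t\!\!\int\partial_t\tfrac1T\,d\rho^\infty .
$$

Inside the brackets, $\sigma$, $w$ and $\varphi$ are evaluated at $\theta$. Completing the square yields

$$
\mathcal H(t)+\int_0^t\!\!\int_Q\Big\langle\sigma\Big|\zeta-\frac{\sigma\xi+wA}{2\sigma}\Big|^2\Big\rangle\le\int_0^t\!\!\int_Q\langle R\rangle+\int_0^t\!\!\int\partial_t\tfrac1T\,d\rho^\infty, \tag{4.2}
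$$

where

$$R(\theta)=\frac{|\sigma(\theta)\xi+w(\theta)A|^2}{4\sigma(\theta)}+\varphi(\theta)\operatorname{div}A+\gamma(\theta-T)\,\partial_t\tfrac1T .$$

*Step 3. The remainder is quadratic.* Since $w(T)A=\sigma(T)\xi$ and $\nabla\varphi(T)=w(T)\xi$,

$$R(T)=\sigma(T)|\xi|^2+\varphi(T)\operatorname{div}A=\operatorname{div}\big(\varphi(T)A\big).$$

This integrates to zero over $Q$. By (3.5),

$$R'(T)=w'(T)\,\xi\cdot A+\frac{w(T)}{T^2}\operatorname{div}A-\frac{\gamma\,\partial_tT}{T^2}=\frac{\operatorname{div}(\sigma(T)\xi)-\gamma\,\partial_tT}{T^2}=0 .$$

The function $R$ is a linear combination of $\sigma$, $w$, $w^2/\sigma$, $\varphi$, $\theta$ and $1$, with coefficients bounded by $C\mathsf m(t)$. These six functions are smooth and bounded by $C(1+\theta)$. Use Taylor's formula for $\theta/T\in[\frac12,2]$, and $\ell(\theta/T)\ge c(1+\theta)$ elsewhere. This gives

$$|R(\theta)-R(T)|\le C\,\mathsf m(t)\,\ell(\theta/T).$$

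*Step 4. Conclusion.* By (4.1), the right-hand side of (4.2) is at most $C\int_0^t\mathsf m\,\mathcal H$. Since $\mathsf m$ is integrable, Gronwall's lemma gives $\mathcal H\equiv0$. The subsequence was arbitrary, so (a) holds.

Under $\mu_{T(t)}^N$, a fixed deviation in (b) has probability at most $e^{-cN^d}$ for large $N$. Thus (b) follows from (a) and the entropy inequality.

Finally, (4.1) gives $\pi_{t,u}=\delta_{T(t,u)}$, and then (4.2) gives $\zeta=\xi$. Property (iii) now proves (c). ∎

## 5 Proof of Theorem 3.2

The proof has three parts: compactness, identification of the limiting forces by Theorem 3.1, and passage to the limit.

### 5.1 Compactness

*Step 1. Slow variables.* The mass $\rho_t^N(Q)$ is constant in time and bounded in $N$. By (2.3) and (2.4), $\mathcal E_N(P_t^N)$ is bounded and nonincreasing, and

$$H(P_t^N|\mu)\le CN^d,\qquad\int_0^{t_*}\mathcal I_N\le C .$$

Apply (2.5) to $F=N^{-d}\sum_xJ(x/N)\eta_x$. With (2.1) we obtain

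$$\Big|\frac d{dt}\int J\,d\rho_t^N\Big|\le C\|\nabla J\|_\infty\,\mathcal I_N^{1/2}.$$

The theorems of Helly and Arzelà–Ascoli provide $E$ and $\rho$.

*Step 2. Local laws and forces.* Extend configurations by $1$ outside $\Lambda_N$. Let $\nu^N$ be the distribution of $(t,x/N,\tau_x\eta)$, where $t$ has Lebesgue measure on $[0,t_*]$, $x$ is uniform in $\Lambda_N$, and $\eta$ has law $P_t^N$.

By superadditivity of entropy, the averaged one-site marginals have bounded relative entropy with respect to $m_{\theta_0}$. They are therefore tight in $(0,\infty)$. Along a subsequence,

$$\nu^N\rightharpoonup dt\,du\,\nu_{t,u},$$

where $\nu_{t,u}$ is a shift-invariant probability measure on $\Omega$ with finite mean energy.

For $b=(x,x+e_i)\subset\Lambda_N$ put $Z_i^N=N\sqrt{a_b}\,\partial_bf_t/f_t$, and put $Z_i^N=0$ otherwise. Then $\int|Z^N|^2d\nu^N=\int_0^{t_*}\mathcal I_N$. Pass to a limit of the joint distributions of $(t,x/N,\tau_x\eta,Z^N)$. Let $Z$ be the conditional mean of the last variable given the others, and set $\omega_i=Z_i/\sqrt{a_{(0,e_i)}}$. Lower semicontinuity and Jensen's inequality give

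$$
\int_0^t\!\!\int_Q\sum_i\nu_{s,u}[a_{(0,e_i)}\omega_i^2]\,du\,ds\le\liminf_N\int_0^t\mathcal I_N. \tag{5.1}
$$

Suppose $F(t,u,\eta)$ is continuous and $F^2/a_{(0,e_i)}\le C(1+\eta_0+\eta_{e_i})^\beta$ for some $\beta<1$. The energy bound makes this quotient uniformly integrable. Hence, on every time interval $I$,

$$
\int_IN^{1-d}\sum_x\mu\big[F(t,x/N,\tau_x\eta)\,\partial_{(x,x+e_i)}f_t\big]dt\ \longrightarrow\ \int_I\!\int_Q\nu_{t,u}[F\omega_i]\,du\,dt. \tag{5.2}
$$

*Step 3. Fast equilibria.* Let $\Lambda$ be a box, $b\subset\Lambda$ and $g\in C_c^\infty((0,\infty)^\Lambda)$. By (2.6) and (5.2), weighted space-time averages of $P_t^N[\tau_x\partial_b^*g]$ are $O(1/N)$. Thus $\nu_{t,u}[\partial_b^*g]=0$ for almost every $(t,u)$.

The vector fields $\partial_b$ span the tangent space of each energy simplex. Consequently, given $S_\Lambda=\sum_{x\in\Lambda}\eta_x$, the vector $(\eta_x/S_\Lambda)_{x\in\Lambda}$ has the Dirichlet law with all parameters equal to $\gamma$.

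By the ergodic theorem, $\theta_k=S_{B_k}/(\gamma|B_k|)$ converges almost surely to a finite limit $\theta(\eta)$. A Dirichlet vector consists of independent Gamma variables divided by their sum. Letting $k\to\infty$ therefore gives

$$\nu_{t,u}=\int\mu_\theta\,\pi_{t,u}(d\theta),$$

where $\pi_{t,u}$ is the law of $\theta(\eta)$. It has no mass at $0$, because $\nu_{t,u}$ is carried by $\Omega$.

### 5.2 Identification of the forces

By (5.1), $\omega(t,u,\cdot)$ is a form at temperature $\theta$ for almost every $(t,u,\theta)$. We show that it is harmonic. By Lemma 2.2, countably many test functions suffice.

*Step 1. Closedness.* The oriented sum of $\partial_bf_t$ around a square vanishes. Since $\partial_b^*$ and $\partial_{b'}^*$ commute, we also have

$$\mu[\partial_bf_t\,\partial_{b'}^*g]=\mu[\partial_{b'}f_t\,\partial_b^*g]$$

for $g$ as in (3.1). Sum translates of these identities against a smooth macroscopic test function and use (5.2). A bounded shift in the argument of that function costs $O(1/N)$. Both closedness conditions follow, with $\nu_{t,u}$ in place of $\mu_\theta$.

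We may multiply $g$ by a test function of sites outside $\Lambda$. By a monotone class argument we may then multiply it by any bounded measurable function of $\theta(\eta)$. Hence (3.1) holds for $\pi_{t,u}$-almost every $\theta$.

*Step 2. Orthogonality.* Take $g\in\mathcal C$ and $J\in C_c^\infty((0,t_*)\times\operatorname{int}Q)$. For $F=N^{-d}\sum_xJ(t,x/N)\tau_xg$ we have, uniformly,

$$N^d\,\partial_{(x,x+e_i)}F=J(t,x/N)\,\tau_x(\mathrm Dg)_i+O(1/N).$$

Insert $F$ in (2.5), integrate in time and divide by $N$. Since $\partial_tF$ is bounded, (5.2) yields

$$
\sum_i\nu_{t,u}\big[a_{(0,e_i)}\,\omega_i\,(\mathrm Dg)_i\big]=0. \tag{5.3}
$$

To separate the temperatures, replace $g$ by $g\,\lambda(\theta_k)$ with $\lambda\in C_c^\infty(\mathbb R)$. A fixed bond crosses the boundary of $O(k^{d-1})$ translates of $B_k$, and each contributes a derivative of size $O(k^{-d})$. Therefore

$$\mathrm D\big(g\,\lambda(\theta_k)\big)\to\lambda(\theta(\eta))\,\mathrm Dg$$

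boundedly and almost surely. Thus (5.3) holds under almost every $\mu_\theta$.

Theorem 3.1 now gives

$$
\omega(t,u,\cdot)=\omega^{\zeta(t,u,\theta)}\quad\mu_\theta\text{-a.s.},\qquad\text{where }\zeta(t,u,\theta)=\mu_\theta[\omega(t,u,\cdot)]. \tag{5.4}
$$

### 5.3 Liminf estimates and balance laws

*Part (i).* The first inequality follows by testing $\nu^N$ with $\min(\eta_0,k)$ and letting $k\to\infty$.

For the second, fix $\vartheta>0$ and a time interval $I$. Let $\bar\nu$ be the average of $\nu_{t,u}$ over $I\times Q$. Relative entropy is superadditive over disjoint boxes, convex and lower semicontinuous. Hence the liminf of the time average of $N^{-d}H(P_t^N|\mu_\vartheta)$ is at least the specific relative entropy of $\bar\nu$ with respect to $\mu_\vartheta$.

Specific relative entropy is the average of its values on the ergodic components [Geo88, Ch. 15]. For $\mu_\theta$ it equals $\mathsf E(\theta)+\gamma\theta/\vartheta+\gamma\log\vartheta$. By (2.3),

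$$\int_I\big(E(t)+\rho_t(Q)/\vartheta\big)dt\ge\int_I\!\int_Q\langle\mathsf E+\gamma\theta/\vartheta\rangle .$$

Let $\vartheta\to\infty$ and vary $I$.

*Part (ii).* Combine (2.4), (5.1), (5.4) and (3.3).

*Part (iii).* By (2.6), $P_t^N[j_b]=-\mu[a_b\partial_bf_t]$. Since $\alpha<1$, (5.2) applies to continuous macroscopic multiples of $a_{(0,e_i)}$. Equations (5.4) and (3.3) identify the limiting current. The balance law follows from (2.5) with $F=N^{-d}\sum_xJ(t,x/N)\eta_x$.

*Part (iv).* With $S=r+s$, define

$$\psi(r,s)=(rs)^{1-\gamma}\int_0^r\big(z(S-z)\big)^{\gamma-1}\big(e^{-z}-e^{z-S}\big)\,dz .$$

The integrand is odd about $S/2$, so $\psi$ is symmetric. For $r\le s$ we have $0\le\psi\le2^{\gamma-1}\min(r,1)$. Hence $\psi^2/a\le CS^{1-\alpha}$, and (5.2) applies because $\alpha>0$. Writing $\psi_b=\psi(\eta_x,\eta_y)$ for $b=(x,y)$, differentiation gives

$$
\partial_b^*\psi_b=\chi(\eta_y)-\chi(\eta_x). \tag{5.5}
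$$

Let $b=(0,e_i)$. For $g\in\mathcal C$, shift invariance gives

$$\mu_\theta[\psi_b(\mathrm Dg)_i]=\sum_x\operatorname{Cov}_{\mu_\theta}\big(\chi(\eta_{e_i})-\chi(\eta_0),\tau_xg\big)=0 .$$

Testing (5.5) with $\eta_{e_i}$ gives $\mu_\theta[\psi_b]=\operatorname{Cov}_{m_\theta}(\chi(r),r)=w(\theta)$. Therefore $\mu_\theta[\psi_b\,\omega_i^\zeta]=w(\theta)\zeta_i$.

By (2.6), (5.2) and (5.4),

$$\int_s^tN^{1-d}\sum_{(x,x+e_i)\subset\Lambda_N}A_i(\cdot,x/N)\,P^N\big[\chi(\eta_{x+e_i})-\chi(\eta_x)\big]\ \longrightarrow\ \int_s^t\!\!\int_Q\langle w\zeta\rangle\cdot A .$$

Sum by parts on the left. The boundary terms are $O(1/N)$, since $A\cdot n=0$ and $\chi$ is bounded. The limit is thus also $-\int_s^t\int_Q\langle\varphi\rangle\operatorname{div}A$. ∎

## 6 Proof of Theorem 3.1

By scaling we take $\theta=1$, and in this section we write $\mu=\mu_1$ and $m=m_1$. After subtracting $\omega^\zeta$, we must show that a harmonic form of mean zero vanishes. We construct a small potential for it in a large box and use a localization of this potential in (3.2). Let $\mathcal F_\Lambda$ be the $\sigma$-field generated by the energies in $\Lambda$.

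### 6.1 Sublinear growth

Let $\omega$ be closed with mean zero. Since its sums around squares vanish, there is a unique random function $v:\mathbb Z^d\to\mathbb R$ with $v_0=0$ and $v_y-v_x=\omega_{(x,y)}$ for all bonds. Define

$$[v]_n=\min_{c\in\mathbb R}\Big(\sum_{x\in B_n}\eta_x(v_x-c)^2\Big)^{1/2}.$$

**Lemma 6.1.** *We have $\mu\big[[v]_n\big]=o(n^{1+d/2})$.*

*Proof. Step 1. Avoiding cold sites.* Let $x^*$ be the site of largest energy in $x+B_1$, and put $\tilde v_x=v_{x^*}$. The field $\tilde v_x-v_x$ is stationary and integrable. Hence $\tilde v$ has stationary increments of mean zero.

Let $\Sigma_x$ be the total energy in $x+B_2$, and let $\underline\eta_x$ be the $d$-th smallest energy in that box. Since $\mu(\underline\eta_x<\delta)\le C\delta^{d\gamma}$, we have $1/\underline\eta_x\in L^q$ for all $q<d\gamma$. The sites $x^*$ and $(x+e_i)^*$ lie in $x+B_2$ and have energy at least $\underline\eta_x$.

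The box $x+B_2$ is a Cartesian product of $d$ paths, so it stays connected when any $d-1$ vertices are removed. Every site $y$ in it can therefore be joined to $x^*$ by a simple path in the box whose vertices, except possibly $y$, have energy at least $\underline\eta_x$. Apply Cauchy–Schwarz and (2.1) along such paths, for $y=x$ and $y=(x+e_i)^*$. This gives

$$X_x^2:=\eta_x(v_x-\tilde v_x)^2+\sum_i(\tilde v_{x+e_i}-\tilde v_x)^2\le C(1+\Sigma_x)^2\big(1+1/\underline\eta_x\big)\sum_{b\subset x+B_2}a_b\omega_b^2 .$$

The last sum is integrable. Because $\gamma>1$, its prefactor lies in $L^q$ for some $q>d$. By Hölder's inequality,

$$X_x\in L^p(\mu)\qquad\text{for some }p\in\Big(\frac{2d}{d+1},\,2\Big).$$

In particular $p>1$.

*Step 2. The local error.* Since $p<2$,

$$\mu\Big[\Big(\sum_{B_n}\eta_x(v_x-\tilde v_x)^2\Big)^{1/2}\Big]\le\mu\Big[\Big(\sum_{B_n}X_x^p\Big)^{1/p}\Big]\le Cn^{d/p}\le Cn^{(d+1)/2}.$$

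*Step 3. The large scales.* Interpolate $x/n\mapsto\tilde v_x/n$ multilinearly on $[-1,1]^d$ and subtract its mean $c_n/n$. By the ergodic theorem, the gradients converge weakly to zero in $L^p([-1,1]^d)$, almost surely. Since $p>2d/(d+2)$, the embedding $W^{1,p}\subset L^r$ is compact for some $r>2$. Hence

$$Y_n:=\frac1n\Big(|B_n|^{-1}\sum_{B_n}|\tilde v_x-c_n|^r\Big)^{1/r}\to0\quad\text{almost surely}.$$

By the Sobolev–Poincaré inequality, $Y_n$ is bounded in $L^p(\mu)$. Hölder's inequality gives

$$\Big(\sum_{B_n}\eta_x(\tilde v_x-c_n)^2\Big)^{1/2}\le Cn^{1+d/2}\,Y_n\Big(|B_n|^{-1}\sum_{B_n}\eta_x^{r/(r-2)}\Big)^{(r-2)/(2r)} .$$

The last factor has bounded moments of every order. As $p>1$, the expectation of the right-hand side is $o(n^{1+d/2})$. Together with Step 2 this proves the lemma. ∎

### 6.2 A truncated potential

**Proposition 6.2.** *Let $\omega$ be closed with mean zero. There are $U_n\in C_c^\infty((0,\infty)^{B_n})$ with*

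$$
\mu[U_n^2]=o(n^{d+2}),\qquad\sum_{b\subset B_n}\mu\big[a_b(\partial_bU_n-\omega_b)^2\big]=o(n^d). \tag{6.1}
$$

*Proof. Step 1. A potential.* For $b\subset B_n$ put $\omega_b^n=\mu[\omega_b|\mathcal F_{B_n}]$, and let $v^n=\mu[v|\mathcal F_{B_n}]$. Martingale convergence for $\sqrt{a_b}\,\omega_b$ and shift invariance give

$$
\sum_{b\subset B_n}\mu\big[a_b(\omega_b^n-\omega_b)^2\big]=o(n^d). \tag{6.2}
$$

Write $S=\sum_{B_n}\eta_x$. By closedness, $\omega^n$ defines a distributionally closed $L^2_{\rm loc}$ one-form on almost every open simplex $\{S=S_0\}$. These simplices are convex. Hence there is a measurable function $\mathcal U$, in $H^1_{\rm loc}$ on almost every simplex, with $\partial_b\mathcal U=\omega_b^n$. It is unique up to a function of $S$.

*Step 2. Smallness in probability.* The variables $z_x=\sqrt{\eta_x}$ are independent, with uniformly log-concave density proportional to $z^{2\gamma-1}e^{-z^2}$. The dimension-free $L^1$ Poincaré inequality for such measures [BL96] gives

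$$
\mu\big[|F-\mu[F]|\big]\le C\,\mu\Big[\Big(\sum_x\eta_x(\partial_{\eta_x}F)^2\Big)^{1/2}\Big]. \tag{6.3}
$$

Fix $S_0$ and take $F(\eta)=\mathcal U(\eta')$ with $\eta'=S_0\eta/S$. Then

$$\partial_{\eta_x}F=\frac{S_0}S\Big(v_x^n-\sum_y\frac{\eta_y'}{S_0}v_y^n\Big)(\eta'),\qquad\sum_x\eta_x(\partial_{\eta_x}F)^2=\frac{S_0}S\,[v^n]_n^2(\eta').$$

The vector $\eta'$ has law $\mu(\cdot\,|S=S_0)$ and is independent of $S$. Also $\mu[S^{-1/2}]\le C|B_n|^{-1/2}$. Thus (6.3), applied first to truncations, shows that $\mathcal U$ is integrable on almost every simplex. Normalize it by $\mu[\mathcal U|S]=0$. Then

$$\mu\big[|\mathcal U|\,\mathbf 1_{\{S\le2\gamma|B_n|\}}\big]\le C\mu\big[[v^n]_n\big]\le C\mu\big[[v]_n\big]=o(n^{1+d/2}).$$

The second inequality is Jensen's inequality for the seminorm $[\cdot]_n$, whose weights are $\mathcal F_{B_n}$-measurable. The last equality is Lemma 6.1.

Since $\mu(S>2\gamma|B_n|)\to0$, there are numbers $M_n=o(n^{1+d/2})$ with $\mu(|\mathcal U|\ge M_n)\to0$.

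*Step 3. Truncation.* Let $U=\max(-M_n,\min(\mathcal U,M_n))$. Then $\mu[U^2]\le M_n^2$ and

$$\partial_bU-\omega_b=\mathbf 1_{\{|\mathcal U|<M_n\}}(\omega_b^n-\omega_b)-\mathbf 1_{\{|\mathcal U|\ge M_n\}}\,\omega_b .$$

The variables $a_b\omega_b^2$ are translates of $d$ integrable functions, so they are uniformly integrable. With (6.2), this proves (6.1) for $U$. Lemma 2.2 provides the smooth approximation $U_n$. ∎

### 6.3 A boundary estimate

Averaging out one endpoint of a bond produces the function $1/s$ after integration by parts. For $\gamma\le2$ this function is not in $L^2(m)$. A Hardy inequality compensates for that.

**Lemma 6.3.** *Let $g\in C_c^\infty((0,\infty)^2)$, $F(r)=\int g(r,s)\,m(ds)$ and $\partial=\partial_s-\partial_r$. Then*

$$\mu\big[a\,(F')^2\big]\le C\mu\big[a(\partial g)^2\big]+C\mu\big[(g-F)^2\big].$$

*Proof.* Put $\tilde g=g-F$. Integrate by parts in $s$ and use $(\gamma-1)m[1/s]=1$ to obtain

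$$F'(r)=-\int\partial g\,m(ds)-(\gamma-1)\int\frac{\tilde g}s\,m(ds).$$

Let $Y(r,s)=W(r)(1+s)^{-2}$ and $X=\mu[Y\tilde g^2/s]$, which is finite. Apply Cauchy–Schwarz and (2.2) to the first integral. Split the second at $s=\delta<1$ and apply Cauchy–Schwarz to both parts. Since $W$ is bounded, we get

$$
\mu[W(F')^2]\le C\mu[a(\partial g)^2]+C\delta^{\gamma-1}X+C\delta^{-2}\mu[\tilde g^2]. \tag{6.4}
$$

Next use $\mu[Y\partial(\tilde g^2)]=\mu[\tilde g^2\,\partial^*Y]$. There are no boundary terms, because $\gamma>1$. The functions $\partial Y$ and $Y/r$ are bounded, so

$$(\gamma-1)X\le2X^{1/2}\mu\big[sY(\partial\tilde g)^2\big]^{1/2}+C\mu[\tilde g^2].$$

Now $\partial\tilde g=\partial g+F'$, $sY\le Ca$ and $sY\le W$. Therefore

$$X\le C\big(\mu[a(\partial g)^2]+\mu[W(F')^2]+\mu[\tilde g^2]\big).$$

Insert this in (6.4), and choose $\delta$ small enough to absorb the term $\mu[W(F')^2]$. The first bound in (2.2) finishes the proof. ∎

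### 6.4 Conclusion

Let $\omega$ be harmonic with mean zero, and take $U=U_n$ from Proposition 6.2. The functions $F_k=\mu[U|\mathcal F_{B_k}]$ belong to $\mathcal C$ and form a martingale. By (6.1) there is $k=k(n)\in[n/2,n)$ with

$$\mu\big[(F_{k+1}-F_k)^2\big]=o(n^{d+1}).$$

Use $F_k$ in (3.2):

$$
0=\sum_{b\subset B_k}\mu[a_b\omega_b\,\partial_bF_k]+\sum_{b\in\partial B_k}\mu[a_b\omega_b\,\partial_bF_k]. \tag{6.5}
$$

Here $\partial B_k$ is the set of bonds with exactly one endpoint in $B_k$.

For $b\subset B_k$ we have $\partial_bF_k=\mu[\partial_bU|\mathcal F_{B_k}]$. By (6.1), and by (6.2) with $k$ in place of $n$, the first sum equals

$$|B_k|\,\|\omega\|_1^2+o(n^d).$$

For $b\in\partial B_k$, let $y$ be its outer endpoint and put $g_b=\mu[U|\mathcal F_{B_k\cup\{y\}}]$. Different boundary bonds have different outer endpoints. By independence, the functions $g_b-F_k$ are the projections of $F_{k+1}-F_k$ onto mutually orthogonal subspaces. Apply Lemma 6.3 to $g_b$, with the other energies fixed, and then Jensen's inequality:

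$$\sum_{b\in\partial B_k}\mu\big[a_b(\partial_bF_k)^2\big]\le C\sum_{b\in\partial B_k}\mu\big[a_b(\partial_bU)^2\big]+C\mu\big[(F_{k+1}-F_k)^2\big]=O(n^d)+o(n^{d+1}).$$

There are $O(n^{d-1})$ boundary bonds. By Cauchy–Schwarz, the second sum in (6.5) is therefore

$$O\big(n^{(d-1)/2}\big)\cdot o\big(n^{(d+1)/2}\big)=o(n^d).$$

Divide (6.5) by $|B_k|$ and let $n\to\infty$. This gives $\omega=0$ and proves Theorem 3.1. ∎

## References

[ADS15] S. Andres, J.-D. Deuschel, M. Slowik. Invariance principle for the random conductance model in a degenerate ergodic environment. *Ann. Probab.* 43 (2015).

[BDS11] Y. Brenier, C. De Lellis, L. Székelyhidi Jr. Weak-strong uniqueness for measure-valued solutions. *Comm. Math. Phys.* 305 (2011).

[BL96] D. Bakry, M. Ledoux. Lévy–Gromov's isoperimetric inequality for an infinite dimensional diffusion generator. *Invent. Math.* 123 (1996).

[BLR00] F. Bonetto, J. L. Lebowitz, L. Rey-Bellet. Fourier's law: a challenge to theorists. In *Mathematical Physics 2000*, Imperial College Press, 2000.

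[BS21] K. Bannai, M. Sasada. Varadhan's decomposition of shift-invariant closed $L^2$-forms for large scale interacting systems on the Euclidean lattice. arXiv:2111.08934.

[CLO23] G. Canestrari, C. Liverani, S. Olla. Heat equation from a deterministic dynamics. Preprint, 2023.

[CS98] C. Croke, V. Sharafutdinov. Spectral rigidity of a compact negatively curved manifold. *Topology* 37 (1998).

[DHM25] Y. Deng, Z. Hani, X. Ma. Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory. Preprint, 2025.

[DL11] D. Dolgopyat, C. Liverani. Energy transfer in a fast-slow Hamiltonian system. *Comm. Math. Phys.* 308 (2011).

[FGW24] T. Funaki, C. Gu, H. Wang. Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process. arXiv:2404.12234.

[FHS19] F. Flegel, M. Heida, M. Slowik. Homogenization theory for the random conductance model with degenerate ergodic weights and unbounded-range jumps. *Ann. Inst. H. Poincaré Probab. Statist.* 55 (2019).

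[FS16] M. Fathi, M. Simon. The gradient flow approach to hydrodynamic limits for the simple exclusion process. In *From Particle Systems to Partial Differential Equations III*, Springer, 2016.

[FUY96] T. Funaki, K. Uchiyama, H.-T. Yau. Hydrodynamic limit for lattice gas reversible under Bernoulli measures. *IMA Vol. Math. Appl.* 77 (1996).

[Geo88] H.-O. Georgii. *Gibbs Measures and Phase Transitions.* De Gruyter, 1988.

[GG08] P. Gaspard, T. Gilbert. Heat conduction and Fourier's law by consecutive local mixing and thermalization. *Phys. Rev. Lett.* 101 (2008).

[GGM22] A. Giunti, C. Gu, J.-C. Mourrat. Quantitative homogenization of interacting particle systems. *Ann. Probab.* 50 (2022).

[Liv04] C. Liverani. On contact Anosov flows. *Ann. of Math.* 159 (2004).

[LO12] C. Liverani, S. Olla. Toward the Fourier law for a weakly interacting anharmonic crystal. *J. Amer. Math. Soc.* 25 (2012).

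[LOS15] C. Liverani, S. Olla, M. Sasada. Diffusive scaling in energy Ginzburg–Landau dynamics. Preprint, 2015.

[LSU68] O. A. Ladyženskaja, V. A. Solonnikov, N. N. Ural'ceva. *Linear and Quasilinear Equations of Parabolic Type.* AMS, 1968.

[Lvs72] A. N. Livšic. Cohomology of dynamical systems. *Math. USSR Izv.* 6 (1972).

[MPS21] A. Mielke, M. A. Peletier, A. Stephan. EDP-convergence for nonlinear fast-slow reaction systems with detailed balance. *Nonlinearity* 34 (2021). arXiv:2010.08458.

[Var93] S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions II. In *Asymptotic Problems in Probability Theory*, Longman, 1993.

[Yau91] H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg–Landau models. *Lett. Math. Phys.* 22 (1991).
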